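\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{subsection}

\newtheorem{lmm}[subsection]{Lemma}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{rmk}[subsection]{Remark}
\newtheorem{notation}[subsection]{Notation}
\newtheorem{construction}[subsection]{Construction}

\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\eps}{\varepsilon}

\title{Surface singularities with the same link and the same Seifert form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the abstract link and the integral Seifert form, taken together, do not determine the embedded topological type of an isolated surface singularity in $\Cb^3$. We construct arbitrarily many singularities with the same resolution graph, integral Seifert form, tangent cone and motivic zeta function, no two of which are topologically equivalent. Their knots are even pairwise non-concordant. All of them become topologically equivalent after one suspension.
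\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

To a germ $f:(\Cb^n,0)\to(\Cb,0)$ with an isolated critical point, J.~Milnor \cite{m68} attached a fibred knot $K\subset S^{2n-1}$, whose cone is the embedded germ $f^{-1}(0)$. The main algebraic invariant of this knot is its integral Seifert form, which determines both the monodromy and the intersection form of the Milnor fibre. For $n\geq 4$, A.~Durfee \cite{d74} and M.~Kato \cite{k74} proved that it determines the knot. For $n=2$, Ph.~Du~Bois and F.~Michel \cite{dm94} proved that it does not. In both cases the abstract manifold $K$ adds nothing to the Seifert form.

The case $n=3$ is different. Here the oriented manifold $K$ is a very strong invariant: by a theorem of W.~Neumann \cite{n81}, it is equivalent to the graph of the minimal good resolution. S.~S.-T.~Yau conjectured that $K$ and the characteristic polynomial of the monodromy determine the embedded topological type. E.~Artal Bartolo \cite{a94} disproved this with two singularities whose monodromies have different Jordan forms. He also found singularities with the same Seifert form and different links \cite{a91}. In each of these examples, either the link or the Seifert form tells the two germs apart. This leaves the following question, which is Yau's conjecture with the characteristic polynomial replaced by the whole Seifert form.
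\begin{quote}
\emph{Do the abstract link and the integral Seifert form of an isolated surface singularity in $\Cb^3$ determine its embedded topological type?}
\end{quote}
O.~Saeki showed that the answer is positive when $K$ is an integral homology sphere \cite{s88}, and that it is negative in the larger class of all simple fibred $3$-knots \cite{s99}. To our knowledge, it has remained undecided for links of singularities.

We show that the answer is negative, and that the ambiguity is unbounded. For every $n\geq1$, Theorem \ref{main} provides $\binom{2n}{n}$ isolated surface singularities with the same resolution graph and isomorphic integral Seifert forms, which are pairwise topologically inequivalent and whose knots are pairwise non-concordant.

Let us describe the mechanism. We start from the cone over a plane curve $C$ of degree $d$. At each singular point $P$ of $C$ we perturb it by a term of degree $d+k_P$, the integers $k_P$ being chosen independently of one another. On the blow-up of the origin, the function then has the principal part
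\[
t^d\,(x^p+y^q+t^{k_P})
\]
at $P$. We use the two cases
\[
(p,q,k_P)=(2,7,14\tau),\qquad (p,q,k_P)=(3,4,12\tau).
\]
Both contribute to the link the product of a circle and a surface of genus $3$, glued with twist $\tau$. Thus the link sees $\tau$ and the component of $C$ through $P$, but not $(p,q)$. On the other hand, the contribution of $P$ splits off orthogonally from the Seifert form. Thus the Seifert form depends on $\tau$ and $(p,q)$, but not on the component through $P$. The embedding sees all three. Indeed, the argument of $f$ winds $d+k_P$ times along the circle factor, and we recover this integer from the cohomology of the pair $(S^5,K)$.

\subsection*{Applications and related works}
It is classical that different Brieskorn manifolds may be diffeomorphic circle bundles, see \cite{m75}. The idea of exchanging two pieces of a singularity without changing its Seifert form is due to Du~Bois and Michel \cite{dm94}. The decomposition of the Milnor fibre along tubes around the singular lines of the cone is that of D.~Siersma \cite{si90}. Saeki's isotopy criteria \cite{s99}, and the concordance criterion of V.~Blanl{\oe}il and Saeki \cite{bs02}, ask for the comparison of Seifert forms to be compatible with a diffeomorphism of the links. The invariant of Section \ref{sec:self} is a cohomological obstruction of this kind.

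The examples of \cite{a94} come from Zariski pairs of tangent cones; see \cite{eiot26} for a recent account of the known pairs of surface singularities with equal links and monodromy zeta functions. Our examples all have one and the same tangent cone. In particular, they say nothing about Zariski's multiplicity question. That question is answered negatively in four variables in \cite{o26}, by way of the Durfee--Kato theorem. Our result shows that in three variables an argument of this kind cannot be completed merely by checking that the links agree as well.

\subsection*{Outline of the paper}
\begin{itemize}
\item In Section \ref{sec:review} we recall what we need about algebraic knots and graph manifolds.
\item In Section \ref{sec:self} we define the self-linking form of a $3$-knot, prove its invariance and compute it on product pieces.
\item In Section \ref{sec:cones} we construct the singularities and describe their resolution graphs and their knots.
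\item In Section \ref{sec:seifert} we compare their Seifert forms and their motivic zeta functions.
\item In Section \ref{sec:main} we compare their embedded topological types and prove the main theorem.
\item Appendix \ref{app} contains the proof of a transversality statement.
\end{itemize}

\subsection*{Notation}
\begin{itemize}
\item $S$ is the unit sphere of $\Cb^3$, and $S\to\Pb^2$ is the Hopf fibration;
\item homology and cohomology have integer coefficients, and $H^*_c$ is cohomology with compact supports;
\item a $3$-knot is a closed connected oriented smooth $3$-dimensional submanifold of $S$;
\item the interior of $N$ is denoted by $N^\circ$.
\end{itemize}

\section{Review of algebraic knots in the five-sphere}\label{sec:review}

\subsection*{Pages and Seifert forms}

\begin{defn}
A smooth function $\phi:S\to\Cb$ is \emph{admissible} if $0$ is a regular value of $\phi$ and $\arg\phi$ has no critical point outside $\phi^{-1}(0)$. In this case we put
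\[
K_\phi=\phi^{-1}(0),\qquad \Pi_\phi=\phi^{-1}(\Rb_{\geq0}).
\]
The \emph{page} $\Pi_\phi$ is a compact $4$-manifold with boundary $K_\phi$. The \emph{Seifert form} of $\phi$ is the bilinear form $(a,b)\mapsto\lk(a,b^+)$ on $H_2(\Pi_\phi)$. Here $a$ and $b$ are cycles in the interior of the page, and $b^+$ is $b$ pushed in the direction of increasing argument.
\end{defn}

\begin{lmm}\label{isotopy}
Let $(\phi_\sigma)_{\sigma\in[0,1]}$ be a smooth family of admissible functions. There is an ambient isotopy of $S$ carrying $(\Pi_{\phi_0},K_{\phi_0})$ to $(\Pi_{\phi_1},K_{\phi_1})$ and identifying the Seifert forms.
\end{lmm}
\begin{proof}
The compact sets $\{(\sigma,z):\phi_\sigma(z)\in\Rb_{\geq0}\}$ and $\{(\sigma,z):\phi_\sigma(z)=0\}$ are manifolds which project submersively to $[0,1]$. We apply Ehresmann's theorem and the isotopy extension theorem. The coorientation of the page is preserved by continuity.
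\end{proof}

If $f:(\Cb^3,0)\to(\Cb,0)$ has an isolated critical point, then $z\mapsto f(\rho z)$ is admissible for all small $\rho>0$ and its zero set is connected \cite{m68}. This defines the $3$-knot $K_f$ and the Seifert form of $f$.

\begin{defn}
Two germs $f$ and $f'$ are \emph{topologically equivalent} if the germs of pairs $(\Cb^3,f^{-1}(0))$ and $(\Cb^3,f'^{-1}(0))$ at the origin are homeomorphic.

A \emph{concordance} between $3$-knots $K$ and $K'$ is a locally flat topological embedding $e:K\times[0,1]\to S\times[0,1]$ such that $e^{-1}(S\times\{i\})=K\times\{i\}$ for $i=0,1$, $e(z,0)=(z,0)$, and $e(z,1)=(h(z),1)$ for a homeomorphism $h:K\to K'$. We say that $h$ is \emph{induced} by the concordance.
\end{defn}

\begin{thm}[Saeki \cite{s89}]\label{saeki}
Two germs $f,f'$ with isolated critical points are topologically equivalent if and only if the pairs $(S,K_f)$ and $(S,K_{f'})$ are homeomorphic.
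\end{thm}

\subsection*{Graph manifolds}
Let $K$ be a closed connected orientable $3$-manifold. By a \emph{reduced decomposition} of $K$ we mean a nonempty finite family of disjoint tori with the following two properties. First, it cuts $K$ into pieces $S^1\times\Sigma$, where $\Sigma$ is a compact connected orientable surface of negative Euler characteristic. Second, on each torus the fibres $S^1\times\{\mathrm{pt}\}$ of the two sides have nonzero intersection number. The absolute value of this number is the \emph{twist} of the torus.

\begin{thm}[Waldhausen \cite{w67}]\label{waldhausen}
A homeomorphism between two manifolds with reduced decompositions is isotopic to one which maps pieces to pieces and fibres to fibres. In particular, the latter preserves the twists.
\end{thm}

\section{The self-linking form}\label{sec:self}

\begin{construction}\label{nabla}
Let $K\subset S$ be a $3$-knot and let $U=S\setminus K$. By Alexander duality $H^1(U)\simeq\Z$; we choose a generator $\xi$. Since $H^j(S)=0$ for $1\leq j\leq4$, the coboundary
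\[
\delta:H^j(K)\to H^{j+1}_c(U)
\]
is an isomorphism for $j=1,2$. Hence there is a unique homomorphism $\nabla:H^1(K)\to H^2(K)$ such that
\begin{equation}\label{eq:nabla}
\delta(\nabla\alpha)=\xi\cup\delta\alpha .
\end{equation}
\end{construction}

\begin{defn}
The \emph{self-linking form} of $K$ is the bilinear form on $H^1(K)$ given by
\[
\lambda_K(\alpha,\beta)=\langle\nabla\alpha\cup\beta,[K]\rangle .
\]
It is well defined up to a global sign. Let $V\subset K$ be open. The \emph{level} $m_K(V)\geq0$ is the greatest common divisor of the integers $\lambda_K(\alpha,\beta)$, where $\alpha$ and $\beta$ run through the image of $H^1_c(V)\to H^1(K)$.
\end{defn}

\subsection*{Functorial behaviour}

\begin{prop}\label{invariance}
Let $K,K'$ be $3$-knots. Let $h:K\to K'$ be a homeomorphism which is induced by a homeomorphism $(S,K)\to(S,K')$ or by a concordance. For every homeomorphism $h_1$ isotopic to $h$ and every open $V\subset K$, we have
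\[
m_{K'}(h_1(V))=m_K(V).
\]
\end{prop}
\begin{proof}
As $h_1^*=h^*$ on cohomology, it suffices to prove that $h^*\circ\nabla=\pm\nabla\circ h^*$. For a homeomorphism of pairs, this follows from the naturality of \eqref{eq:nabla}.

For a concordance, let $W$ be its image and let $U_W=(S\times[0,1])\setminus W$. By Alexander--Lefschetz duality, the inclusions of $S\setminus K$ and of $S\setminus K'$ at the two ends of $U_W$ induce isomorphisms on $H^1$. So a generator of $H^1(U_W)$ restricts to a generator at each end. The coboundary $H^j(W)\to H^{j+1}_c(U_W)$ is again an isomorphism for $j=1,2$. Therefore \eqref{eq:nabla} defines a map $H^1(W)\to H^2(W)$, which is compatible, up to sign, with the restrictions to the two ends. These restrictions are isomorphisms, and they differ by $h^*$.
\end{proof}

\subsection*{Product pieces}

\begin{prop}\label{level}
Let $\phi$ be an admissible function such that $K=K_\phi$ is connected. Let $N\subset S$ be an open subset identified with $S^1\times B$, where $B$ is an open $4$-ball. Assume that:
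\begin{enumerate}
\item $K\cap N=S^1\times\Sigma$, where $\Sigma$ is a connected noncompact orientable surface of positive genus;
\item on $N\setminus K$ we have $\phi/|\phi|=e^{im\theta}u(w)$, where $m$ is a positive integer and $u:B\setminus\Sigma\to S^1$.
\end{enumerate}
Then $m_K(S^1\times\Sigma)=m$.
\end{prop}
\begin{proof}
The class of $\phi/|\phi|$ takes the value $\pm1$ on a meridian, so we may take it as $\xi$. Its restriction to $S^1\times(B\setminus\Sigma)$ is $m\,\eta\times1+1\times[u]$, where $\eta$ generates $H^1(S^1)$. Write $\delta_B$ for the coboundary $H^j_c(\Sigma)\to H^{j+1}_c(B\setminus\Sigma)$.

Since $H^0_c(\Sigma)=0$, every element of $H^1_c(S^1\times\Sigma)$ has the form $1\times a$ with $a\in H^1_c(\Sigma)$. Since $H^3_c(B)=0$, there is $c\in H^2_c(\Sigma)$ with $[u]\cup\delta_Ba=\delta_Bc$. In $H^3_c(N\setminus K)$ we get
\[
\xi\cup\delta(1\times a)=m\,\eta\times\delta_Ba+1\times\delta_Bc=\delta(-m\,\eta\times a+1\times c).
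\]
Extension by zero commutes with coboundaries and with the cup product by $\xi$. Hence $\nabla$ sends the extension by zero of $1\times a$ to that of $-m\,\eta\times a+1\times c$.

Let $b\in H^1_c(\Sigma)$. We have $c\cup b=0$ for degree reasons. Therefore the value of $\lambda_K$ on the extensions by zero of $1\times a$ and $1\times b$ is
\[
\pm\, m\,\langle a\cup b,[\Sigma]\rangle .
\]
As $\Sigma$ has positive genus, its cup product pairing takes the value $1$.
\end{proof}

\section{Perturbations of a cone with prescribed twists}\label{sec:cones}

In what follows, a \emph{cusp} is a plane curve singularity of type $A_6$ or $E_6$.

\begin{notation}\label{setup}
Let $C_1,C_2\subset\Pb^2$ be irreducible curves of degrees $d_1,d_2\geq2$ whose singular points are all cusps. We assume that they meet transversally at smooth points, and that $d=d_1+d_2$ is prime to $42$. Let $F$ be a reduced equation of $C=C_1\cup C_2$ and let $s$ be the cardinality of $\Sing C$. To a point $P\in\Sing C$ we attach the integers
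\[
(p,q)=(2,2),\ (2,7),\ (3,4),\qquad o_P=\operatorname{lcm}(p,q)=2,\ 14,\ 12,
\]
according as $P$ is a node, of type $A_6$, or of type $E_6$.

Fix a linear form $\ell$ which vanishes at no singular point of $C$. By the classification of simple singularities, there are holomorphic coordinates $w=(x,y)$ centred at $P$ in which
\[
F/\ell^d=g_P(w):=x^p+y^q .
\]
We choose $r>0$ so small that the closed balls $B_P=\{|w|\leq r\}$ lie in these charts, are disjoint, and avoid the line $\ell=0$.

For $Q\in\Sing C$, let $\ell_Q$ be a linear form which vanishes at $Q$ and at no other singular point. Put
\[
u_P=c_P\prod_{Q\neq P}(\ell_Q/\ell)^7,
\]
where the constant $c_P$ is such that $u_P(P)=1$. The function $u_P$ vanishes to order $7$ at every other singular point.
\end{notation}

\begin{construction}
A \emph{system of twists} is a family $\tau=(\tau_P)_{P\in\Sing C}$ of integers $\tau_P\geq7s$. We put $k_P=o_P\tau_P$ and
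\begin{equation}
f_\tau=F+\sum_{P\in\Sing C}\ell^{\,d+k_P}u_P .
\end{equation}
The term indexed by $P$ is a homogeneous polynomial of degree $d+k_P$. In particular, the initial form of $f_\tau$ is $F$.
\end{construction}

\subsection*{A smooth model}
Let $N_P\subset S$ be the preimage of $B_P$ under the Hopf fibration. The functions $\theta=\arg\ell$ and $w$ identify $N_P$ with $S^1\times B_P$, compatibly with the standard orientations. On $N_P$, the function $|\ell|$ is positive and depends on $w$ only.

\begin{construction}
Fix a smooth function $\chi(w)$ which depends only on $|w|$, is equal to $1$ for $|w|\leq r/2$, and vanishes near $|w|=r$. For $\eps>0$, define $\psi_\tau:S\to\Cb$ to be equal to $F$ outside the tubes $N_P$, and put
\begin{equation}\label{eq:model}
\psi_\tau=|\ell|^d\,e^{id\theta}\bigl(g_P(w)+\eps\,\chi(w)\,e^{ik_P\theta}\bigr)\qquad\text{on }N_P .
\end{equation}
\end{construction}

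The following lemma is proved in Appendix \ref{app}.

\begin{lmm}\label{model}
For all sufficiently small $\rho,\eps>0$ and all $\sigma\in[0,1]$, the function
\[
z\mapsto(1-\sigma)\rho^{-d}f_\tau(\rho z)+\sigma\,\psi_\tau(z)
\]
is admissible.
\end{lmm}

Taking $\sigma=0$, we see that $f_\tau$ has an isolated singularity at the origin. By Lemma \ref{isotopy}, its knot and its Seifert form are those of $\psi_\tau$. We write $K_\tau$ and $\Pi_\tau$ for the knot and the page of $\psi_\tau$. When we compare finitely many systems of twists, we use the same small $\eps$ for all of them.

\begin{prop}\label{pieces}
The manifold $K_\tau$ has a reduced decomposition with the following pieces.
\begin{enumerate}
\item For $i=1,2$, a circle bundle $M_i$ over the surface $C_i\setminus\bigcup_PB_P^\circ$.
\item For every cusp $P$, the piece $V_P=K_\tau\cap N_P$. It is the product of a circle and a surface of genus $3$ with one boundary component.
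\end{enumerate}
If $P$ is a cusp of $C_i$, then $V_P$ is attached to $M_i$ along a torus of twist $\tau_P$, and
\begin{equation}\label{eq:level}
m_{K_\tau}(V_P^\circ)=d+k_P .
\end{equation}
\end{prop}
\begin{proof}
Outside the open tubes, $K_\tau$ is the Hopf preimage of $C\setminus\bigcup_PB_P^\circ$. This gives $M_1$ and $M_2$. Their bases are connected and have at least $d_1d_2\geq4$ boundary circles. So these bundles are trivial and their bases have negative Euler characteristic.

Fix $P\in\Sing C$ and drop it from the notation for $g$, $o$ and $k$. The circle acts on $B_P$ by
\[
\omega\cdot(x,y)=(e^{i\omega o/p}x,\ e^{i\omega o/q}y),
\]
and $g(\omega\cdot w)=e^{io\omega}g(w)$. We introduce new coordinates $(\theta,w')$ on $N_P$ by $w=(\tau_P\theta)\cdot w'$. Then \eqref{eq:model} becomes
\begin{equation}\label{eq:untwisted}
\psi_\tau=|\ell|^d\,e^{i(d+k)\theta}\bigl(g(w')+\eps\chi(w')\bigr).
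\end{equation}
Hence $K_\tau\cap N_P=S^1\times\Sigma_P$, where $\Sigma_P=\{g+\eps\chi=0\}$.

Consider the functions $g+\eps((1-\sigma)\chi+\sigma)$ for $\sigma\in[0,1]$. They are equal to $g+\eps$ for $|w'|\leq r/2$, and they are $C^1$-close to $g$ for $r/2\leq|w'|\leq r$. So their zero sets are regular and transverse to $\partial B_P$. It follows that $\Sigma_P$ is diffeomorphic to the Milnor fibre of $g$. This is an annulus if $P$ is a node. If $P$ is a cusp, it has genus $(p-1)(q-1)/2=3$ and one boundary component.

Each boundary circle $\gamma$ of $\Sigma_P$ is a free orbit of the circle action, which induces the boundary orientation on it. A Hopf fibre is given by $w=\mathrm{const}$, so its class in $H_1(S^1\times\gamma)$ is $[S^1]-\tau_P[\gamma]$. For a cusp, this shows that the twist is $\tau_P$. For a node, $S^1\times\Sigma_P$ is a thickened torus joining $M_1$ to $M_2$, and we absorb it into $M_1$. The two boundary circles of the annulus have opposite classes, so the resulting torus has twist $2\tau_P\neq0$. Thus the decomposition is reduced.

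Finally, \eqref{eq:level} follows from \eqref{eq:untwisted} and Proposition \ref{level}.
\end{proof}

\subsection*{The resolution graph}

\begin{prop}\label{graph}
Let $\tau,\tau'$ be systems of twists which agree at the nodes. Assume that, for $i=1,2$, they take the same values on the cusps of $C_i$, counted with multiplicity. Then $f_\tau^{-1}(0)$ and $f_{\tau'}^{-1}(0)$ have good resolutions with isomorphic weighted dual graphs. In particular, their links are diffeomorphic as oriented manifolds.
\end{prop}
\begin{proof}
Blow up the origin of $\Cb^3$. The strict transform $X$ of $f_\tau^{-1}(0)$ meets the exceptional plane along $C$. At the smooth points of $C$ it is smooth and transverse to this plane. Near $P\in\Sing C$, we use the coordinates $(x,y)$ and $t=\ell$. The pull-back of $f_\tau$ is
\begin{equation}\label{eq:chart}
t^d\Bigl(x^p+y^q+t^{k}u_P+\sum_{Q\neq P}t^{k_Q}u_Q\Bigr),\qquad k=k_P .
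\end{equation}
Give $(x,y,t)$ the weights $(k/p,k/q,1)$. The terms indexed by $Q\neq P$ have weight greater than $7k/q\geq k$. So the equation of $X$ has principal part $x^p+y^q+t^k$.

We perform the blow-up of $X$ at $P$ with these weights. Its exceptional curve $D_P$ is the smooth completion of the affine curve $x^p+y^q+1=0$. It has genus $0$ for a node and genus $3$ for a cusp. The new surface is smooth along this affine curve.

There is one point at infinity of $D_P$ for each branch of $C$ at $P$. Its stabiliser has order $\gcd(k/p,k/q)=\tau_P$. Near it, the surface is the quotient of a smooth germ by this cyclic group, acting with weights $(1,-1)$ on two coordinates whose product is $t$. The two axes give $D_P$ and the strict transform of the branch. Resolving this $A_{\tau_P-1}$-point inserts a chain of $\tau_P-1$ rational $(-2)$-curves between them.

We have obtained a good resolution. Its exceptional curves are the $D_P$, the curves in the chains, and the normalisations $\widetilde C_i$ of the $C_i$. The function $\ell$ vanishes to order one along each of them. The noncompact part of its divisor meets only the $\widetilde C_i$, with intersection numbers $d_i$. Since a principal divisor has degree zero on every compact curve, we find that $D_P^2=-1$ for a cusp, that $D_P^2=-2$ for a node, and that
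\[
\widetilde C_i^{\,2}=-d_i-\#(C_i\cap\Sing C).
\]
Thus the subgraph contributed by a cusp $P$ depends only on $\tau_P$, and not on the type of $P$. The claim follows, the link being the plumbed manifold of the graph.
\end{proof}

\section{Comparison of Seifert forms and of zeta functions}\label{sec:seifert}

\begin{defn}
Two systems of twists are \emph{rearrangements} of each other if they agree at the nodes and differ by a permutation of the cusps of $C$ which preserves their types. The permutation may move a cusp of $C_1$ to a cusp of $C_2$.
\end{defn}

\subsection*{Seifert forms}
For a cusp $P$, put $\Pi_P=\Pi_\tau\cap N_P$ and $Y_P=\Pi_\tau\cap\partial N_P$. Let $\Pi_0$ be the part of $\Pi_\tau$ outside the open tubes $N_P^\circ$ of the cusps. The curve $g_P=0$ is transverse to $\partial B_P$, and near $\partial N_P$ the argument of $\psi_\tau$ increases along Hopf fibres. Hence $\Pi_\tau$ and $K_\tau$ are transverse to $\partial N_P$.

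\begin{lmm}\label{interface}
We have $H_2(Y_P)=0$, and the map $H_1(Y_P)\to H_1(N_P)\simeq\Z$ is an isomorphism.
\end{lmm}
\begin{proof}
By \eqref{eq:model},
\[
Y_P=\{(\theta,w)\in S^1\times\partial B_P:\ e^{id\theta}g_P(w)\in\Rb_{\geq0}\}.
\]
This set is preserved by the flow $(\theta,x,y)\mapsto(\theta+\omega,\,e^{-id\omega/p}x,\,e^{-id\omega/q}y)$. So $\theta:Y_P\to S^1$ is a fibre bundle. Its fibre $\Sigma$ is the page of the $(p,q)$ torus knot, and its monodromy is $h^{-d}$, where $h$ is the periodic monodromy of that knot.

The eigenvalues of $h$ on $H_1(\Sigma)$ are the products $\zeta\zeta'$ with $\zeta^p=\zeta'^q=1$ and $\zeta,\zeta'\neq1$, see \cite[\S 9]{m68}. Since $d$ is prime to $pq$, raising to the power $-d$ permutes them. Therefore $h^{-d}$ has the same characteristic polynomial as $h$, namely
\[
\frac{(T^{pq}-1)(T-1)}{(T^p-1)(T^q-1)} .
\]
This polynomial takes the value $1$ at $T=1$. So $1-h^{-d}$ is invertible on $H_1(\Sigma)$. The Wang sequence now shows that $\theta:Y_P\to S^1$ is a homology equivalence. So is $\theta:N_P\to S^1$.
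\end{proof}

\begin{lmm}\label{splitting}
The inclusions induce an isomorphism
\[
H_2(\Pi_0)\oplus\bigoplus_{P\text{ cusp}}H_2(\Pi_P)\xrightarrow{\ \sim\ }H_2(\Pi_\tau).
\]
This decomposition is orthogonal on both sides for the Seifert form. The form on $H_2(\Pi_0)$ does not depend on the twists of the cusps. The form on $H_2(\Pi_P)$ depends, up to isomorphism, only on the type of $P$ and on $\tau_P$.
\end{lmm}
\begin{proof}
Consider the Mayer--Vietoris sequence
\[
\bigoplus_PH_2(Y_P)\to H_2(\Pi_0)\oplus\bigoplus_PH_2(\Pi_P)\to H_2(\Pi_\tau)\to\bigoplus_PH_1(Y_P).
\]
By Lemma \ref{interface}, the first term vanishes and each map $H_1(Y_P)\to H_1(\Pi_P)$ is injective. Hence the last arrow is zero, which gives the isomorphism.

Represent a class in $H_2(\Pi_P)$ by a cycle $a$ contained in $N_P^\circ$. Since $H_2(N_P^\circ)=0$, both $a$ and $a^+$ bound $3$-chains in $N_P^\circ$. So they have linking number zero with every $2$-cycle outside $N_P^\circ$. This proves orthogonality on both sides.

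For the same reason, the form on $H_2(\Pi_P)$ is computed by intersection numbers inside $N_P^\circ$. It therefore depends only on the cooriented submanifold $\Pi_P$ of the oriented manifold $N_P$. In the coordinates $(\theta,w)$, this submanifold is
\[
\bigl\{e^{id\theta}\bigl(x^p+y^q+\eps\chi(w)e^{ik_P\theta}\bigr)\in\Rb_{\geq0}\bigr\}\subset S^1\times\{|w|\leq r\},
\]
cooriented by increasing argument. As $d,r,\chi$ and $\eps$ are fixed, it depends only on $(p,q,k_P)$.

Lastly, outside the tubes of the cusps the function $\psi_\tau$ does not involve the twists of the cusps.
\end{proof}

\begin{cor}\label{seifert}
If $\tau'$ is a rearrangement of $\tau$, the integral Seifert forms of $f_\tau$ and $f_{\tau'}$ are isomorphic. \qed
\end{cor}

\subsection*{Motivic zeta functions}
We recall the formula of Denef and Loeser \cite[\S 3]{dl01}. Let $\pi$ be an embedded resolution of $f$, and let $E_j$ be the components of the total transform. Let $n_j$ and $\nu_j-1$ be the orders along $E_j$ of $f\circ\pi$ and of the Jacobian of $\pi$. The motivic zeta function of $f$ at the origin is
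\[
\sum_{I\neq\emptyset}(\mathbb{L}-1)^{|I|-1}\bigl[\widetilde E_I^\circ|_{\pi^{-1}(0)}\bigr]\prod_{j\in I}\frac{\mathbb{L}^{-\nu_j}T^{n_j}}{1-\mathbb{L}^{-\nu_j}T^{n_j}} .
\]
Here $\widetilde E_I^\circ$ is the cyclic cover of the stratum $E_I^\circ$ obtained by extracting a root of order $\gcd(n_j)_{j\in I}$ of the unit in the local monomial expression of $f\circ\pi$. This series determines the Hodge spectrum and the local topological zeta function \cite{dl01}.

\begin{prop}\label{zeta}
If $\tau'$ is a rearrangement of $\tau$, then $f_\tau$ and $f_{\tau'}$ have the same motivic zeta function at the origin.
\end{prop}
\begin{proof}
After blowing up the origin, the total transform has normal crossings away from $\Sing C$. The strata there are $\Pb^2\setminus C$, with the cover $F=1$, and $C\setminus\Sing C$, with the trivial cover. Their contribution does not depend on $\tau$.

At $P\in\Sing C$, the second factor of \eqref{eq:chart} is convenient and Newton non-degenerate, with principal part $x^p+y^q+t^{k_P}$. The total transform is thus resolved by a toric modification in the coordinates $(x,y,t)$ which is an isomorphism away from $P$ and depends only on $(p,q,k_P)$. The strata above $P$ and their covers are defined by the face polynomials. Their numerical data are determined by the Newton polyhedron, by $d$, and by the Jacobian $t^2$ of the first blow-up. So the contribution of $P$ depends only on $(d,p,q,k_P)$.
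\end{proof}

\section{Comparison of embedded topological types}\label{sec:main}

Fix an integer $n\geq1$.

\begin{lmm}\label{curves}
There are curves $C_1,C_2$ as in Notation \ref{setup}, with $d_1\neq d_2$, each of which has exactly $n$ points of type $A_6$ and $n$ points of type $E_6$.
\end{lmm}
\begin{proof}
Fix $2n$ points of $\Cb^2\subset\Pb^2$, with affine coordinates $(x,y)$ centred at each of them. Assign the type $A_6$ to $n$ of them and the type $E_6$ to the others. Consider the linear system of curves of degree $e$ whose affine equation is, at each of these points, a scalar multiple of $x^p+y^q$ modulo terms of order at least $8$.

For all large $e$, the $7$-jets at these points can be prescribed arbitrarily, and the system has no other base point. A general member then has singularities of the assigned types at the chosen points. By Bertini's theorem it is smooth elsewhere. It is irreducible, because all its singular points are unibranch.

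Choose two such curves, of different degrees whose sum is prime to $42$. After moving the second one by a general projective transformation, they meet transversally at smooth points.
\end{proof}

\begin{construction}\label{family}
Take $C_1,C_2$ as in Lemma \ref{curves}, and let $\Omega$ be a set of $2n$ distinct integers $\geq7s$. For each subset $J\subset\Omega$ of cardinality $n$, choose a system of twists $\tau(J)$ as follows. Every node has twist $7s$. The twists of the cusps are distributed bijectively according to the table
\[
\begin{array}{c|cc}
 & \text{type }A_6 & \text{type }E_6\\ \hline
\text{cusps of }C_1 & J & \Omega\setminus J\\
\text{cusps of }C_2 & \Omega\setminus J & J
\end{array}
\]
We put $f_J=f_{\tau(J)}$ and $K_J=K_{\tau(J)}$.
\end{construction}

\begin{thm}\label{main}
The $\binom{2n}{n}$ polynomials $f_J$ have isolated singularities at the origin of $\Cb^3$. They have:
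\begin{enumerate}
\item the same resolution graph, and hence orientation-preservingly diffeomorphic links;
\item isomorphic integral Seifert forms;
\item the same initial form and the same motivic zeta function at the origin, and hence the same multiplicity, Hodge spectrum and local topological zeta function.
\end{enumerate}
If $J\neq J'$, then $f_J$ and $f_{J'}$ are not topologically equivalent, and their knots are not concordant.
\end{thm}
\begin{proof}
The singularities are isolated by Lemma \ref{model}. Each row of the table contains every element of $\Omega$ exactly once, so (1) follows from Proposition \ref{graph}. The same is true of each column, so the systems $\tau(J)$ are rearrangements of one another. Hence (2) and (3) follow from Corollary \ref{seifert} and Proposition \ref{zeta}.

Suppose that $f_J$ and $f_{J'}$ are topologically equivalent, or that their knots are concordant. Using Theorem \ref{saeki} in the first case, we get a homeomorphism $h:K_J\to K_{J'}$ to which Proposition \ref{invariance} applies. By Theorem \ref{waldhausen}, it is isotopic to a homeomorphism $h_1$ which respects the decompositions of Proposition \ref{pieces}.

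The pieces $V_P$ are those with only one boundary torus. The base of $M_i$ has genus $\binom{d_i-1}{2}-6n$, and these two numbers are different. So $h_1$ maps the piece $M_1$ of $K_J$ to the piece $M_1$ of $K_{J'}$.

Let $j\in J$. In $K_J$ there is exactly one piece $V_P$ attached to $M_1$ with twist $j$. Likewise, there is exactly one such piece $V_{P'}$ in $K_{J'}$. As $h_1$ preserves twists, $h_1(V_P)=V_{P'}$. The point $P$ is of type $A_6$. By Proposition \ref{invariance} and \eqref{eq:level},
\[
d+14j=m_{K_J}(V_P^\circ)=m_{K_{J'}}(V_{P'}^\circ)=d+o_{P'}\,j .
\]
Thus $o_{P'}=14$. This means that $P'$ is of type $A_6$, that is, $j\in J'$. We have shown that $J\subset J'$, and so $J=J'$.
\end{proof}

\begin{cor}
For each $e\geq2$, the $\binom{2n}{n}$ germs $f_J(z_1,z_2,z_3)+z_4^e$ on $(\Cb^4,0)$ are all topologically equivalent.
\end{cor}
\begin{proof}
The Seifert form of a sum of germs in separate variables is the tensor product of their Seifert forms, up to a sign depending only on the numbers of variables \cite{sa74}. In four variables, the integral Seifert form of an isolated singularity determines its knot up to isotopy \cite{d74,k74}.
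\end{proof}

\begin{rmk}
The self-linking form vanishes when the link is a rational homology sphere. Our method therefore does not decide the question of the introduction within that class.
\end{rmk}

\appendix
\section{}\label{app}

We prove Lemma \ref{model}. Let $\phi$ be the function in its statement, and put $\kappa=\max(\rho,\eps)\leq1$. We have to check that, at every point of $S$,
\begin{itemize}
\item[$(*)$] either $d\phi$ is surjective, or $\phi\neq0$ and $d\arg\phi\neq0$.
\end{itemize}
This is an open condition on the $1$-jet of $\phi$. It is not affected by multiplying $\phi$ by a positive smooth function.

\subsection*{Outside the tubes}
On the compact set $S\setminus\bigcup_PN_P^\circ$, the function $F$ satisfies $(*)$. Indeed, $C$ is smooth outside the open balls, and $\arg F$ increases along Hopf fibres. On this set $\phi-F=O(\kappa)$ in the $C^1$ norm, uniformly in $\sigma$. So $\phi$ satisfies $(*)$ there when $\kappa$ is small.

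\subsection*{Inside a tube}
Fix $P\in\Sing C$ and write $g=g_P$, $k=k_P$. On $N_P$ we may replace $\phi$ by
\[
\Theta=|\ell|^{-d}\phi=e^{id\theta}\bigl(g(w)+R(\theta,w)+e^{ik\theta}Z(w)\bigr),
\]
where
\[
R=(1-\sigma)\sum_{Q\neq P}\rho^{k_Q}\ell^{k_Q}u_Q,\qquad Z=(1-\sigma)\rho^k|\ell|^ku_P+\sigma\eps\chi .
\]
The number $v=Z(0)=(1-\sigma)\rho^k|\ell|(0)^k+\sigma\eps$ is real and positive. Recall that $u_Q$ vanishes to order $7$ at $P$ for $Q\neq P$. Hence there is a constant $c$, independent of $\rho,\eps,\sigma$, such that on $N_P$
\begin{gather*}
|R|+|\partial_\theta R|\leq c\kappa|w|^7,\qquad \|d_wR\|\leq c\kappa|w|^6,\\
\|dZ\|\leq cv,\qquad |Z-v|\leq cv|w|,\qquad v\leq c\kappa .
\end{gather*}
Since $g=x^p+y^q$ with $p,q\leq7$, we may also assume that
\[
|w|^6\leq c\,\|dg\|,\qquad |g|\leq c\,|w|\,\|dg\| .
\]

Consider first a point where $\|dg\|>\|d_wR\|+\|dZ\|$. The form $dg$ is complex linear, so it multiplies all lengths by $\|dg\|$ on the complex line orthogonal to its kernel. Hence $d_w\Theta$ is injective on this line. It is therefore surjective onto $\Cb$, and $(*)$ holds.

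At any other point we have
\[
\|dg\|\leq c\kappa|w|^6+cv\leq c^2\kappa\,\|dg\|+cv .
\]
If $c^2\kappa\leq1/2$, this gives $\|dg\|\leq2cv$, and then $|w|^6\leq2c^2v\leq2c^3\kappa$. In particular $|w|$ tends to $0$ with $\kappa$, and each of $g$, $R$, $\partial_\theta R$ and $Z-v$ is $O(v|w|)$. It follows that
\[
\Theta=v\,e^{i(d+k)\theta}\bigl(1+O(|w|)\bigr),\qquad
\partial_\theta\Theta=i\,v\,e^{i(d+k)\theta}\bigl(d+k+O(|w|)\bigr).
\]
For small $\kappa$ we conclude that $\Theta\neq0$ and that
\[
\partial_\theta\arg\Theta=\operatorname{Im}(\partial_\theta\Theta/\Theta)=d+k+O(|w|)\neq0 .
\]
So $(*)$ holds at this point too. \qed

\begin{thebibliography}{EIOT26}

\bibitem[A91]{a91} E.~Artal Bartolo, \emph{Forme de Seifert des singularit\'es de surface}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{313} (1991), 689--692.

\bibitem[A94]{a94} E.~Artal Bartolo, \emph{Forme de Jordan de la monodromie des singularit\'es superisol\'ees de surfaces}, Mem. Amer. Math. Soc. \textbf{109} (1994), no.~525.

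\bibitem[BS02]{bs02} V.~Blanl{\oe}il and O.~Saeki, \emph{A theory of concordance for non-spherical $3$-knots}, Trans. Amer. Math. Soc. \textbf{354} (2002), 3955--3971.

\bibitem[DL01]{dl01} J.~Denef and F.~Loeser, \emph{Geometry on arc spaces of algebraic varieties}, in: European Congress of Mathematics, Vol.~I (Barcelona, 2000), Progr. Math. 201, Birkh\"auser, 2001, 327--348.

\bibitem[DM94]{dm94} Ph.~Du~Bois and F.~Michel, \emph{The integral Seifert form does not determine the topology of plane curve germs}, J. Algebraic Geom. \textbf{3} (1994), 1--38.

\bibitem[D74]{d74} A.~Durfee, \emph{Fibered knots and algebraic singularities}, Topology \textbf{13} (1974), 47--59.

\bibitem[EIOT26]{eiot26} C.~Eyral, M.~Ishikawa, M.~Oka and \"O.~Turhan, \emph{New $\mu$-Zariski pairs of surface singularities}, arXiv:2604.03018.

\bibitem[K74]{k74} M.~Kato, \emph{A classification of simple spinnable structures on a $1$-connected Alexander manifold}, J. Math. Soc. Japan \textbf{26} (1974), 454--463.

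\bibitem[M68]{m68} J.~Milnor, \emph{Singular points of complex hypersurfaces}, Ann. of Math. Studies 61, Princeton University Press, 1968.

\bibitem[M75]{m75} J.~Milnor, \emph{On the $3$-dimensional Brieskorn manifolds $M(p,q,r)$}, in: Knots, groups, and $3$-manifolds, Ann. of Math. Studies 84, Princeton University Press, 1975, 175--225.

\bibitem[N81]{n81} W.~Neumann, \emph{A calculus for plumbing applied to the topology of complex surface singularities and degenerating complex curves}, Trans. Amer. Math. Soc. \textbf{268} (1981), 299--344.

\bibitem[O26]{o26} OpenAI, \emph{Ambiently homeomorphic isolated hypersurface germs in $\Cb^4$ with multiplicities four and five}, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem[S88]{s88} O.~Saeki, \emph{Knotted homology $3$-spheres in $S^5$}, J. Math. Soc. Japan \textbf{40} (1988), 65--75.

\bibitem[S89]{s89} O.~Saeki, \emph{Topological types of complex isolated hypersurface singularities}, Kodai Math. J. \textbf{12} (1989), 23--29.

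\bibitem[S99]{s99} O.~Saeki, \emph{Theory of fibered $3$-knots in $S^5$ and its applications}, J. Math. Sci. Univ. Tokyo \textbf{6} (1999), 691--756.

\bibitem[Sa74]{sa74} K.~Sakamoto, \emph{The Seifert matrices of Milnor fiberings defined by holomorphic functions}, J. Math. Soc. Japan \textbf{26} (1974), 714--721.

\bibitem[Si90]{si90} D.~Siersma, \emph{The monodromy of a series of hypersurface singularities}, Comment. Math. Helv. \textbf{65} (1990), 181--197.

\bibitem[W67]{w67} F.~Waldhausen, \emph{Eine Klasse von $3$-dimensionalen Mannigfaltigkeiten I, II}, Invent. Math. \textbf{3} (1967), 308--333; \textbf{4} (1967), 87--117.

\end{thebibliography}

\end{document}
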